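\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
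\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dm}{\,d\mathfrak{m}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Implosion for the Boltzmann-Fermi-Dirac equation]{On the Inhomogeneous Boltzmann-Fermi-Dirac Equation for Very Hard Potentials and $p$-Wave Scattering: Finite-Time Implosion and Blow-up of Moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Pauli exclusion principle does not prevent singularities in the three-dimensional inhomogeneous Boltzmann-Fermi-Dirac equation. The collision kernel is $|v-v_*|^\gamma b(\cos\theta)$ with bounded $b$ and any $\gamma>\sqrt3$. This includes the $p$-wave kernel $|v-v_*|^5\cos^2\theta$, the low-energy scattering law of identical fermions. (1) Arbitrarily close in the energy norm to any non-saturated equilibrium, we construct smooth data with Gaussian tails whose solutions implode in finite time: $0\le f\le 1$ throughout, but the density becomes infinite at a self-similar rate. (2) The $L^1$ moments of order at least $9$ and all weighted $L^\infty$ norms of these solutions blow up. (3) When $\gamma\le2$, every finite-energy solution with the same data coincides with the imploding one.
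\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A dilute gas of fermions on the torus $\T^3=(\R/2\pi\mathbb Z)^3$ is described by the Boltzmann-Fermi-Dirac equation
\begin{equation}\label{eq:BFD}
\partial_tf+v\cdot\nabla_xf=Q(f),\qquad f(0,x,v)=f_0(x,v),\qquad v\in\R^3,
\end{equation}
where
\[
Q(f)=\int_{\R^3\times\Sp}B\,\big(f'f'_*(1-f)(1-f_*)-ff_*(1-f')(1-f'_*)\big)\,d\sigma dv_* .
\]
Here $f_*,f',f'_*$ are the values of $f(t,x,\cdot)$ at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
We take $B=|v-v_*|^\gamma b(\cos\theta)$, where $\theta$ is the angle between $v-v_*$ and $\sigma$, and we make two assumptions.

\smallskip
\textbf{(H1)} $\gamma>\sqrt3$. No upper bound is imposed.

\textbf{(H2)} The function $b\ge0$ is even and bounded, and
\[
\inf_{\sigma_1,\sigma_2\in\Sp}\int_{\Sp}\min\{b(\sigma_1\cdot\sigma),b(\sigma_2\cdot\sigma)\}\,d\sigma>0 .
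\]

The last condition holds if $b>0$ almost everywhere, and also if $b$ has a positive lower bound for $\theta\in[\pi/4,3\pi/4]$.

Classical inverse power laws and hard spheres have $\gamma\le1$, so (H1) is artificial for a classical gas. For fermions the situation is different. The kernel of identical fermions interacting weakly through a radial potential $\phi$ is a multiple of $|v-v_*|\big(\hat\phi(v-v')-\hat\phi(v-v'_*)\big)^2$; see \cite{BCEP}. The constant term of $\hat\phi$ cancels, and $|v-v'_*|^2-|v-v'|^2=|v-v_*|^2\cos\theta$. Hence the leading term at low energy is a multiple of
\begin{equation}\label{eq:pwave}
B=|v-v_*|^5\cos^2\theta .
\end{equation}
This is the $p$-wave threshold law, which has been measured in cold Fermi gases \cite{DeM}. The same approximation for bosons gives the hard sphere kernel. The kernel \eqref{eq:pwave} satisfies (H1) and (H2).

The non-saturated equilibria of \eqref{eq:BFD} are
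\begin{equation}\label{eq:F}
F\Big(\frac{v-u}{w}\Big),\qquad F(V)=\frac1{1+e^{|V|^2+a}},\qquad a\in\R,\ u\in\R^3,\ w>0 .
\end{equation}
The gas is nearly classical for $a\gg1$ and nearly saturated for $a\ll-1$. When $a,u,w$ are smooth functions of $x$, we call \eqref{eq:F} a \emph{smooth local equilibrium}.

Solutions of \eqref{eq:BFD} obey the Pauli bound $0\le f\le1$. A basic question is whether this bound keeps smooth solutions regular for all time. We show that under (H1) and (H2) it does not.

\subsection{History}
Equation \eqref{eq:BFD} goes back to Nordheim and to Uehling and Uhlenbeck \cite{UU}. Dolbeault \cite{Do} proved global existence and uniqueness for large data when $B$ is integrable. Lions \cite{Lio} and Lu \cite{Lu08} constructed global weak solutions for wider classes of kernels. For solutions near equilibrium, see Ouyang-Wu \cite{OW} and Li \cite{Li}.

The homogeneous equation has a complete global theory. Lu \cite{Lu01} and Lu-Wennberg \cite{LW} treated $0\le\gamma\le1$. An and Park \cite{AP} proved well-posedness for $0\le\gamma\le2$, together with Gaussian lower bounds and, for $\gamma>0$, time-uniform bounds on $L^1$ moments and Gaussian upper bounds.

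In the inhomogeneous setting, Golding and Henderson \cite{GH} showed that the Pauli bound does give global smooth solutions of the Landau-Fermi-Dirac equation with Coulomb potential. They conjectured that singularities may occur for that equation with sufficiently hard potentials, and asked for which potentials exclusion suffices for regularity.

The singularities we use come from gas dynamics. Merle-Rapha\"el-Rodnianski-Szeftel \cite{MRRS} discovered smooth self-similar implosions of the compressible Euler equations and proved their stability up to finitely many modes. This theory was developed in \cite{BCG,CGSS}, and Shao-Wang-Wei-Zhang \cite{SWWZ} obtained the monatomic profiles needed here. Bedrossian-Chen-Gualdani-Ji-Vicol-Yang \cite{BCGJVY} were the first to lift an implosion to a kinetic equation, namely the classical Landau equation with $\sqrt3<\gamma\le2$. Our overall strategy and the threshold $\sqrt3$ are due to them. The closest work to ours is that of Jiang-Shao-Wei-Zhang-Zhou \cite{JSWZZ}, who proved blow-up for the classical cutoff Boltzmann equation with very hard potentials. The non-cutoff case is treated in \cite{NC}. These results concern classical particles. To our knowledge, no implosion was known for \eqref{eq:BFD}.

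\subsection{Main results}
Write $\jb v=(1+|v|^2)^{1/2}$, $\cT=\partial_t+v\cdot\nabla_x$, and $\|f\|_{L^p_s}=\|\jb v^sf\|_{L^p(\T^3\times\R^3)}$. For large integers $m$ and $k$, set
\[
H=H^m\big(\T^3;L^2(\jb v^{2k}dv)\big),\qquad H_\pm=H^m\big(\T^3;L^2(\jb v^{2k\pm\gamma}dv)\big),
\]
\[
\cS(t_1)=\{f\in L^2(0,t_1;H_+):\cT f\in L^2(0,t_1;H_-)\}\subset C([0,t_1];H).
\]
A \emph{strong solution} on $[0,T)$ is a solution of \eqref{eq:BFD} that belongs to $\cS(t_1)$ for all $t_1<T$.

Theorem \ref{thm:profile} below provides velocity and sound speed profiles $(\bU,\bC)$ with similarity exponents $r<3-\sqrt3$ arbitrarily close to $3-\sqrt3$. Assumption (H1) is equivalent to $\frac{3+\gamma}{2+\gamma}<3-\sqrt3$. We can therefore fix a profile with
\begin{equation}\label{eq:r}
r\ge\tfrac54,\qquad \delta\coloneqq(2+\gamma)r-(3+\gamma)>0 .
\end{equation}

\begin{theorem}\label{thm:main}
Assume (H1) and (H2). Let $f_\infty=F((v-u_\infty)/w_\infty)$ be any equilibrium \eqref{eq:F}, let $m,k$ be large enough, and let $\vartheta_0>0$. For every sufficiently small $T>0$ there is a smooth local equilibrium $f_0$ with
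\[
f_0=f_\infty\ \text{ for }|x|\ge\vartheta_0,\qquad \|f_0-f_\infty\|_{L^1_8}\le\vartheta_0,
\]
such that \eqref{eq:BFD} has a unique strong solution $f$ on $[0,T)$, and $f$ has the following properties.

\noindent\textbf{(1)} (Regularity before $T$) The solution is $C^1$ in $t$ and $C^\infty$ in $(x,v)$, and $\jb v^k\partial_{x,v}^\alpha f$ is bounded on $[0,t_1]$ for all $\alpha$ and $t_1<T$. It satisfies $0\le f\le1$ and conserves mass, momentum, and energy.

\noindent\textbf{(2)} (Implosion) For $0\le s\le k-2$, uniformly on $[0,T)\times\T^3$,
\[
\int_{\R^3}f(t,x,v)\jb v^s\,dv\approx\big((T-t)^{1/r}+|x|\big)^{-(3+s)(r-1)} .
\]
In particular, the density at the origin grows like $(T-t)^{-3(r-1)/r}$.

\noindent\textbf{(3)} (Self-similar limit) With the constant $\kappa=\kappa(a)$ of \eqref{eq:kappa}, as $t\to T$,
\[
f\big(t,(T-t)^{1/r}X,(T-t)^{1/r-1}\xi\big)\to F\Big(\kappa\,\frac{\xi-\bU(X)}{\bC(X)}\Big)
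\]
in $L^1(\jb\xi^{k-2}d\xi)$, locally uniformly in $X\in\R^3$.
\end{theorem}

\begin{theorem}\label{thm:moments}
For the solution of Theorem \ref{thm:main}, as $t\to T$,
\[
\|f(t)\|_{L^1_s}\to\infty\quad\text{for all }s\ge9,\qquad \|f(t)\|_{L^\infty_s}\to\infty\quad\text{for all }s>0 .
\]
\end{theorem}

For $\gamma\le2$, we call $g$ a \emph{finite-energy solution} if $0\le g\le1$, $\|g(t)\|_{L^1_2}\le\|f_0\|_{L^1_2}$, and for a.e.\ $(x,v)$ the function $t\mapsto g(t,x+tv,v)$ is absolutely continuous, starts from $f_0(x,v)$, and has derivative $Q(g)(t,x+tv,v)$.

\begin{theorem}\label{thm:weak}
Assume in addition that $\gamma\le2$. Then every finite-energy solution with the datum $f_0$ of Theorem \ref{thm:main} equals $f$ on $[0,T)$.
\end{theorem}

\begin{remark}
For $\sqrt3<\gamma\le2$, the homogeneous equation propagates all $L^1$ moments and a Gaussian upper bound \cite{AP}. By Theorems \ref{thm:moments} and \ref{thm:weak}, both properties fail once $f_0$ depends on $x$, and no other choice of finite-energy solution restores them.
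\end{remark}

\begin{remark}
Theorem \ref{thm:main} applies to the kernel \eqref{eq:pwave}, at every positive temperature, and with no smallness assumption on the mean free path of $f_\infty$. Since \eqref{eq:pwave} is a low-energy law, the physical meaning is that a gas can drive itself out of the low-energy regime in finite time.
\end{remark}

\begin{remark}
We do not reach $\gamma\le\sqrt3$, and in particular we say nothing about hard spheres. Also, $f_0$ is obtained by adjusting finitely many parameters, and we do not claim that the blow-up is stable.
\end{remark}

We now describe the proof. At distance $\ell$ from the singularity, the Knudsen number of the imploding flow is of order $\ell^\delta$. So $f$ should stay close to the local equilibrium carried by the flow. The difficulty is that the temperature varies by an unbounded factor. A Gaussian velocity weight makes the linearized collision operator symmetric, but transport differentiates it and produces a factor cubic in the velocity. A polynomial weight behaves well under transport, but destroys the symmetry.

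The usual remedy is to split the unknown into two parts \cite{Ca,GMM}. We use instead a single weight, whose inverse is the equilibrium Gaussian plus a polynomial tail of height $\ell^{2\delta}$. The linearized operator is coercive, and the quadratic and cubic terms are bounded, uniformly in the height of this tail. The defect of symmetry is of the order of the Knudsen number, so the dissipation absorbs it. The unstable Euler modes are then removed by shooting.

Section \ref{sec:prelim} introduces the approximate solution, and Section \ref{sec:collision} proves the estimates on the collision operator. Sections \ref{sec:euler} and \ref{sec:linear} treat the linearized Euler and kinetic equations. Theorems \ref{thm:main} and \ref{thm:moments} are proved in Section \ref{sec:construction}, and Theorem \ref{thm:weak} in Section \ref{sec:weak}.

\subsection{Notation}
\begin{itemize}
\item We write $\tau=T-t$ and identify $\T^3$ with $[-\pi,\pi)^3$. The symbol $\partial^\alpha$ denotes an $x$-derivative at fixed $v$, and $|\nabla^nU|^2=\sum_{|\alpha|=n}c_\alpha|\partial^\alpha U|^2$ with $c_\alpha=|\alpha|!/\alpha!$.
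\item $A\lesssim A'$ means $A\le CA'$, and $A\approx A'$ means $A\lesssim A'\lesssim A$. Constants may depend on the kernel, the profile, $f_\infty$, $m$, $k$, and the radius $R$ fixed below. They do not depend on $T$ unless we say so.
\item We put $G=e^{-|V|^2}$ and $\mu=F(1-F)$, so that $\mu\approx F\approx G$.
\item A function of the velocity is \emph{microscopic} if its integrals against $1,v,|v|^2$ vanish. This property is preserved by translations and dilations of $v$, and by derivatives in $t$ and $x$.
\end{itemize}

\section{Preliminary}\label{sec:prelim}
In this section, we collect some standard identities and build the approximate solution.

\subsection{Identities for collision integrals}
We refer to \cite{Vi} or \cite[Section 2]{AP} for the following facts. Let
\[
Q^+(f,g)=\int_{\R^3\times\Sp}|v-v_*|^\gamma f'g'_*\,d\sigma dv_* .
\]
Then $Q^+(f,g)=Q^+(g,f)$ and $\int Q^+(f,g)\psi\,dv=\int|v-v_*|^\gamma fg_*\psi'\,d\sigma dv_*dv$. The Carleman representation reads
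\begin{equation}\label{eq:carleman}
Q^+(f,g)(v)=4\int_{\R^3}\frac{f(z)}{|z-v|}\int_{E_{v,z}}g(y)|y-z|^{\gamma-1}\,dy\,dz,
\end{equation}
where $E_{v,z}$ is the plane through $v$ orthogonal to $z-v$. For fixed $v$ and nonnegative $A,\psi$,
\begin{equation}\label{eq:cancel}
\int_{\R^3\times\Sp}A(\theta)\psi(v')\,d\sigma dv_*=2\pi\int_0^\pi\frac{A(\theta)\sin\theta}{\sin^3(\theta/2)}\,d\theta\int_{\R^3}\psi .
\end{equation}
The same formula holds for $v'_*$ with $\cos(\theta/2)$ in place of $\sin(\theta/2)$.

\subsection{The imploding Euler flow}
In terms of the velocity $u$ and the sound speed $c$, isentropic flows of a monatomic gas satisfy
\begin{equation}\label{eq:euler}
\partial_tu+u\cdot\nabla u+3c\nabla c=0,\qquad \partial_tc+u\cdot\nabla c+\tfrac13c\dv u=0 .
\end{equation}

\begin{theorem}[Theorem 1.1 of \cite{SWWZ}]\label{thm:profile}
There is a sequence of exponents $r<3-\sqrt3$ converging to $3-\sqrt3$ with the following property. For each of them there are a smooth radial vector field $\bU$ and a smooth radial function $\bC$ on $\R^3$ such that
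\[
(u,c)=\tau^{1/r-1}(\bU,\bC)(X),\qquad X=x/\tau^{1/r},
\]
solves \eqref{eq:euler}. They satisfy $\bC\gtrsim\jb X^{1-r}$ and $|\nabla^j\bU|+|\nabla^j\bC|\le C_j\jb X^{1-r-j}$ for all $j\ge0$. Moreover, for some $\eta_*>0$,
\begin{equation}\label{eq:repulsive}
\tfrac1r+\lambda_{\min}(\nabla\bU)-|\nabla\bC|\ge\eta_*\quad\text{on }\R^3 .
\end{equation}
\end{theorem}

In the notation of \cite{SWWZ}, $\bU=\bU_E/r$ and $\bC=S_E/(3r)$. The matrix $\nabla\bU$ is symmetric, and \eqref{eq:repulsive} combines the radial and angular repulsivity inequalities stated there. One step of the proof in \cite{SWWZ} is computer assisted.

\subsection{The approximate solution}
Let
\begin{equation}\label{eq:kappa}
\kappa^2=\int|V|^4\mu\,dV\Big/\Big(3\int|V|^2\mu\,dV\Big).
\end{equation}
Fix $R\in(0,1/2)$ and a smooth function $0\le\chi\le1$ that equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$. With $\chi_R=\chi(\cdot/R)$, we define
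\[
\bar u=\chi_Ru+(1-\chi_R)u_\infty,\qquad w=\chi_R\frac c\kappa+(1-\chi_R)w_\infty,\qquad V=\frac{v-\bar u}w,\qquad \bar f=F(V).
\]
Then $Q(\bar f)=0$.

\begin{lemma}\label{lem:euler}
The function $\cT\bar f$ is microscopic for $|x|\le R$.
\end{lemma}
\begin{proof}
Since $\nabla F=-2V\mu$, integration by parts shows that $\bar f$ has density $\rho=\frac23w^3\int|V|^2\mu$ and pressure $p=\frac2{15}w^5\int|V|^4\mu$. As $F$ is radial, the moments of $\cT\bar f$ vanish exactly when $(\rho,\bar u,p)$ solves the full Euler system of a monatomic gas. Here $p$ is a constant multiple of $\rho^{5/3}$, and the sound speed is $(5p/3\rho)^{1/2}=\kappa w$. So that system reduces to \eqref{eq:euler}.
\end{proof}

Next we define a local length scale. Choose $X_1\ge1$ so that
\begin{equation}\label{eq:outgoing}
|\bU|+\bC\le\frac{|X|}{2r}\qquad\text{for }|X|\ge X_1/2,
\end{equation}
and let $\cB=\{|X|<X_1\}$. We always assume $2X_1T^{1/r}\le R$. Let $d(x)$ be smooth on $\T^3\setminus\{0\}$, equal to $|x|$ for $|x|\le1$, and with values in $[1,2]$ elsewhere. Let $\lambda>0$ be smooth, with $\lambda(y)=1$ for $y\le X_1$ and $\lambda(y)=y$ for $y\ge2X_1$. We set
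\[
y=\frac{d(x)}{\tau^{1/r}},\qquad \ell=\tau^{1/r}\lambda(y)\approx\tau^{1/r}+|x|,\qquad \eps=\ell^\delta,\qquad \beta=w^{3+\gamma}.
\]
By Theorem \ref{thm:profile}, and by \eqref{eq:euler} for the time derivatives,
\begin{equation}\label{eq:scales}
w\approx\ell^{1-r},\quad |\partial_t^j\partial^\alpha(\bar u,w)|\lesssim\ell^{1-r-rj-|\alpha|},\quad |\partial_t^j\partial^\alpha\ell|\lesssim\ell^{1-rj-|\alpha|},\quad \beta\approx\eps^{-1}\ell^{-r}.
\end{equation}
Thus $\ell^r$ is the local time scale, $\beta$ is the collision rate, and $\eps$ is the Knudsen number. It follows from \eqref{eq:scales} that any product of the operators $\ell\partial_x$, $\ell^r\partial_t$, $\ell^r\cT$, applied to $F(V)$ or to a polynomial in $V$ times $\mu(V)$, gives a function bounded by $C\jb V^CG(V)$.

\subsection{The macro-micro decomposition}
Let $e_0,\dots,e_4$ be an orthonormal basis of the span of $1,V,|V|^2$ in $L^2(\mu\,dV)$, such that $e_0$ is a positive multiple of $|V|^2$ and $e_j$ is a positive multiple of $V_j$ for $j=1,2,3$. Put $\varphi_i=\mu e_i$ and $(\Pi h)_i=\int he_i\,dV$. As in \cite{LYY}, we write
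\begin{equation}\label{eq:macromicro}
h=U\cdot\varphi+g,\qquad U=\Pi h\in\R^5,\qquad g\text{ microscopic}.
\end{equation}
The symmetric matrices $A^j_{il}=\int V_je_ie_l\mu\,dV$ have $A^j_{0j}=A^j_{j0}=\kappa$. All other entries vanish, by parity and because $e_4$ is orthogonal to $|V|^2$.

\section{Some lemmas for the collision operator}\label{sec:collision}
In this section, all functions depend on $V$ only. We assume $k\ge2\gamma+11$. For $\eta\in[0,1]$, we define
\[
\omega=\mu+\eta\jb V^{-2k},\qquad (f,g)_\eta=\int\frac{fg}\omega\,dV,\qquad \|g\|_\eta^2=(g,g)_\eta,\qquad \|g\|_{\eta,\pm}=\|\jb V^{\pm\gamma/2}g\|_\eta .
\]
All constants are independent of $\eta$, and we drop the index $\eta$ when it is fixed.

\begin{lemma}\label{lem:gain}
If $n>\gamma+3$, then $Q^+(\jb\cdot^{-n},\jb\cdot^{-n})\le C_n\jb V^{\gamma-n}$. Moreover,
\[
\omega'\omega'_*\lesssim\omega,\qquad Q^+(\omega,\omega)\lesssim\jb V^\gamma\omega .
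\]
\end{lemma}
\begin{proof}
By symmetry we may restrict \eqref{eq:carleman} to $|y|\ge|z|$. There $|y|\ge|V|/\sqrt2$ and $|y-z|\le2|y|$. The integral over the plane is therefore at most $C\jb V^{\gamma+1-n}$. Since $\int\jb z^{-n}|z-V|^{-1}dz\lesssim\jb V^{-1}$, the first claim follows. The other two follow from $\jb V\le\jb{V'}\jb{V'_*}$ and
\[
\omega'\omega'_*\lesssim GG_*+\eta\jb{V'}^{-2k}\jb{V'_*}^{-2k}.\qedhere
\]
\end{proof}

The quartic terms in $Q$ cancel, so that $Q(f)=Q_2(f,f)+Q_3(f,f,f)$ with
\[
Q_2(f,g)=\int B(f'g'_*-fg_*),\qquad Q_3(f,g,h)=\int B\big(fg_*(h'+h'_*)-f'g'_*(h+h_*)\big).
\]

\begin{lemma}\label{lem:multi}
We have
\begin{align*}
\|Q_2(f,g)\|_-&\lesssim\|f\|_+\|g\|+\|f\|\|g\|_+,\\
\|Q_3(f,g,h)\|_-&\lesssim\|f\|_+\|g\|\|h\|+\|f\|\|g\|_+\|h\|+\|f\|\|g\|\|h\|_+ .
\end{align*}
\end{lemma}
\begin{proof}
We estimate each term separately, so we may take $b=1$ and $f,g,h\ge0$. By the Cauchy-Schwarz inequality and Lemma \ref{lem:gain},
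\[
Q^+(f,g)^2\lesssim\jb V^\gamma\omega\,Q^+(f^2/\omega,g^2/\omega).
\]
Using $\omega'\omega'_*\lesssim\omega$ and $\int Bh_*^2\lesssim\jb V^\gamma\|h\|^2$ instead, we get
\[
\Big(\int Bf'g'_*h_*\Big)^2\lesssim\jb V^\gamma\omega\,\|h\|^2\,Q^+(f^2/\omega,g^2/\omega).
\]
Both terms are now controlled by $\int Q^+(f^2/\omega,g^2/\omega)\,dV\lesssim\|f\|_+^2\|g\|^2+\|f\|^2\|g\|_+^2$.

In each remaining term, one factor is evaluated at $V$. Since $\|\jb V^\gamma h\|_-=\|h\|_+$, it suffices to prove the pointwise bound
\[
\int Bg_*\lesssim\jb V^\gamma\|g\|,\qquad \int Bf'g'_*+\int Bf_*g'\lesssim\jb V^\gamma\|f\|\|g\| .
\]
The first is the Cauchy-Schwarz inequality. For $\int Bf'g'_*$ we use $|V-V_*|\le\jb{V'}\jb{V'_*}$, the Cauchy-Schwarz inequality with the weights $\tan^{\pm3/2}(\theta/2)$, and \eqref{eq:cancel}. Both angular integrals then equal $\int_0^\pi(\sin\frac\theta2\cos\frac\theta2)^{-3/2}\sin\theta\,d\theta$, which is finite. For $\int Bf_*g'$ we use $|V-V_*|\le\jb V\jb{V_*}$ and the weights $\sin^{\pm3/2}(\theta/2)$ in the same way.
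\end{proof}

In particular, the usual symmetrization is justified when $\|f\|_+<\infty$. Hence $Q(f)$ is microscopic, and so are the values of all its derivatives with respect to $f$.

The linearized operator $L=-DQ(F)$ is
\[
Lg=\int B\,FF_*(1-F')(1-F'_*)\Big(\frac g\mu+\frac{g_*}{\mu_*}-\frac{g'}{\mu'}-\frac{g'_*}{\mu'_*}\Big)\,d\sigma dV_* .
\]
It satisfies $L\varphi_i=0$ and $\|Lg\|_-\lesssim\|g\|_+$. Since $FF_*(1-F')(1-F'_*)\approx GG_*=G'G'_*$, we can write $L=\nu-K$ with
\begin{equation}\label{eq:K}
\nu_0\jb V^\gamma\le\nu(V)\le C\jb V^\gamma,\qquad |Kg|\le CQ^+(|g|,G)+C\jb V^\gamma G\int\jb{V_*}^\gamma|g_*|\,dV_* .
\end{equation}
Here $\nu_0>0$ and $C$ do not depend on $k$.

\begin{lemma}\label{lem:tail}
Let $\vartheta>0$. If $k$ is large enough, and then $N$ is large enough, we have for all $\eta\in[0,1]$
\[
\|\one_{|V|>N}Kg\|_-+\|K(\one_{|V|>N}g)\|_-\le\vartheta\|g\|_+ .
\]
\end{lemma}
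\begin{proof}
For the last term in \eqref{eq:K}, this follows from $\mu\le\omega\lesssim\jb V^{-2k}$. For the other term we use a Schur test with $\psi=\jb V^k$. For $D\subset\R^3$, let
\[
I_D(V)=\frac{Q^+(\one_D\psi^{-1},G)}{\jb V^\gamma\psi^{-1}},\qquad J_D(V)=\frac1{\jb V^\gamma\psi}\int|V-V_*|^\gamma G_*(\one_D\psi)(V')\,d\sigma dV_* .
\]
Since $\omega\psi=\mu\psi+\eta\psi^{-1}$ and $G'G'_*=GG_*$, we have $Q^+(\one_D\omega\psi,G)\le C(I_D+J_D)\jb V^\gamma\omega\psi$, with $C$ independent of $k$. We insert this in
\[
Q^+(\one_D|g|,G)^2\le Q^+(\one_D\omega\psi,G)\;Q^+\Big(\one_D\frac{g^2}{\omega\psi},G\Big)
\]
and integrate over a set $D'$. This gives
\begin{equation}\label{eq:schur}
\|\one_{D'}Q^+(\one_D|g|,G)\|_-^2\le C\sup_{D'}(I_D+J_D)\;\sup_DJ_{D'}\;\|g\|_+^2 .
\end{equation}

The function $J_{\R^3}$ is bounded, because $|V'|\le|V|+|V_*|$. As $|V'-V_*|=|V-V_*|\cos(\theta/2)$, dominated convergence gives
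\[
\lim_{|V|\to\infty}J_{\R^3}=\pi^{3/2}\int_{\Sp}\cos^k(\theta/2)\,d\sigma=\frac{8\pi^{5/2}}{k+2}.
\]
For $I_{\R^3}$ we use \eqref{eq:carleman} with $G$ in the variable $z$. On $E_{V,z}$ we have $|y-z|^2=|V-z|^2+|y-V|^2$ and $\jb y^{-k}\lesssim\jb z^k\jb{y-z}^{-k}$. So the integral over the plane is $O(\jb z^k\jb{V-z}^{\gamma+1-k})$. For fixed $z$ it is asymptotic to $2\pi|V|^{\gamma+1-k}/(k-\gamma-1)$ as $|V|\to\infty$. The region $|z-V|\le1$ contributes an exponentially small amount. Hence $I_{\R^3}$ is bounded and tends to $8\pi^{5/2}/(k-\gamma-1)$.

We can thus choose $N_0=N_0(k)$ such that $I_{\R^3}+J_{\R^3}\le C/k$ for $|V|>N_0$. By \eqref{eq:schur}, the block $D=D'=\{|V|>N_0\}$ has norm at most $C/k$. It remains to treat the two blocks that couple $\{|V|\le N_0\}$ with $\{|V|>N\}$. Their norms tend to zero as $N\to\infty$ by \eqref{eq:schur}, because $\one_{|V|>N}\le\jb V/N$ shows that $I_{\{|V|>N\}}+J_{\{|V|>N\}}=O(1/N)$ on $\{|V|\le N_0\}$.
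\end{proof}

\begin{proposition}\label{prop:coercive}
If $k$ is large enough, there are $\eta_0,c_1>0$ such that, for all $\eta\in[0,\eta_0]$,
\begin{equation}\label{eq:coercive}
(Lg,g)_\eta\ge c_1\|g\|_{\eta,+}^2\qquad\text{for microscopic }g .
\end{equation}
Consequently $(Lh,h)\ge\frac{c_1}4\|h\|_+^2-C\|h\|^2$ for all $h$. Moreover, for every microscopic $n$ with $\|n\|_-<\infty$ there is a unique microscopic $g$ with $Lg=n$ and $\|g\|_+<\infty$, and $\|g\|_+\lesssim\|n\|_-$.
\end{proposition}
\begin{proof}
We begin with $\eta=0$. For $\psi=g/\mu$, symmetrization gives
\[
(Lg,g)_0\approx\int BGG_*(\psi+\psi_*-\psi'-\psi'_*)^2 .
\]
By the theorem of Baranger and Mouhot \cite[Theorem 1.1]{BM}, which applies under (H2) for $\gamma\ge0$, the right side dominates the squared distance in $L^2(G\,dV)$ from $\psi$ to the span of $1,V,|V|^2$. Hence $(Lg,g)_0\gtrsim\|g\|_0^2$ for microscopic $g$. Lemma \ref{lem:tail} gives $(Lg,g)_0\ge\frac{\nu_0}2\|g\|_{0,+}^2-C\|g\|_0^2$. Combining the two and using \eqref{eq:macromicro}, we obtain
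\begin{equation}\label{eq:gap}
(Lh,h)_0\ge c_0\|h\|_{0,+}^2-C_0|\Pi h|^2\qquad\text{for all }h .
\end{equation}
This inequality does not involve $k$.

Now let $\vartheta$ be small in terms of $c_0,C_0,\nu_0$, and take $k,N$ from Lemma \ref{lem:tail}. Split a microscopic $g$ into $g_1=\one_{|V|\le N}g$ and $g_2=g-g_1$. After increasing $N$, we have $|\Pi g_1|=|\Pi g_2|\le\vartheta\|g\|_\eta$. Since $\omega/\mu\to1$ uniformly on $\{|V|\le N\}$ as $\eta\to0$, \eqref{eq:gap} gives for small $\eta$
\[
(Lg_1,g_1)_\eta\ge\tfrac{c_0}2\|g_1\|_{\eta,+}^2-C_0\vartheta^2\|g\|_\eta^2 .
\]
The other terms of $(Lg,g)_\eta$ are
\[
(\nu g_2,g_2)_\eta-(Kg_2,g)_\eta-(Kg_1,g_2)_\eta\ge\nu_0\|g_2\|_{\eta,+}^2-2\vartheta\|g\|_{\eta,+}^2 .
\]
This proves \eqref{eq:coercive}. The second claim follows from \eqref{eq:macromicro} and $L\varphi_i=0$.

Finally, the Lax-Milgram lemma gives a unique microscopic $g$ such that $(Lg-n,\tilde g)=0$ for all microscopic $\tilde g$. Then $Lg-n$ is a linear combination of the functions $\omega e_i$. It is also microscopic, so it vanishes.
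\end{proof}

We fix such a $k$ for the rest of the paper.

\section{The linearized Euler system}\label{sec:euler}
In this section, we study the macroscopic part of the transport operator. From now on $\varphi=\varphi(V)$ depends on $(t,x,v)$, and $\theta$ denotes a decay exponent. For $U=U(t,x)\in\R^5$, we define $\cE$ and $\cM$ by
\begin{equation}\label{eq:EM}
\cT(U\cdot\varphi)=(\cE U)\cdot\varphi+\cM U,\qquad \cM U\text{ microscopic}.
\end{equation}
Then
\[
\cE U=\partial_tU+\bar u\cdot\nabla U+wA^j\partial_jU+\Gamma U,\qquad \Gamma_{il}=(\Pi\cT\varphi_l)_i,\qquad |\partial^\alpha\Gamma|\lesssim\ell^{-r-|\alpha|}.
\]
The function $\cM U$ is the microscopic part of $wV_j\,\partial_jU\cdot\varphi+U\cdot\cT\varphi$, so it contains no time derivative of $U$.

For $|x|\le R$ the background is exactly self-similar, and $\Gamma=\tau^{-1}\Gamma_0(X)$. With $s=-\log\tau$ and $\tilde U(s,X)=U(t,x)$, we have there
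\[
\tau\cE U=(\partial_s+\cA)\tilde U,\qquad \cA=\Big(\frac Xr+\bU\Big)\cdot\nabla_X+\frac{\bC}\kappa A^j\partial_{X_j}+\Gamma_0 .
\]
As in \cite{MRRS,CGSS}, repulsivity damps the high derivatives. We use the following pointwise form of this fact.

\begin{lemma}\label{lem:top}
Let $n\ge1$ and $\Xi=\nabla^{n-1}\tilde U$. Then
\[
\Big(\frac{\delta_{ij}}r+\partial_i\bU_j\Big)\partial_j\Xi\cdot\partial_i\Xi+\frac{\partial_i\bC}\kappa A^j\partial_j\Xi\cdot\partial_i\Xi\ge\Big(\eta_*-\frac{\|\nabla\bC\|_\infty}n\Big)|\nabla^n\tilde U|^2 .
\]
\end{lemma}
\begin{proof}
Let $1_j$ be the $j$th unit multi-index. By the Cauchy-Schwarz inequality with the weights $\alpha_j+1$, whose sum is $n+2$,
\[
\sum_{|\alpha|=n-1}\frac{(n-1)!}{\alpha!}\Big|\sum_{j=1}^3\partial^{\alpha+1_j}\tilde U_j\Big|^2\le(n+2)\sum_{\alpha,j}\frac{(n-1)!}{(\alpha+1_j)!}|\partial^{\alpha+1_j}\tilde U_j|^2\le\frac{n+2}n\sum_{j=1}^3|\nabla^n\tilde U_j|^2 .
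\]
In view of the form of $A^j$, this gives $|A^j\partial_j\Xi|\le\kappa(1+\frac1n)|\nabla^n\tilde U|$. The lemma now follows from \eqref{eq:repulsive}.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
If $m$ is large enough, there are $\theta\in(\delta/2,\delta)$ and a finite-rank projection $P$ on $H^{m-1}(\cB)$ with the following property. Let $(\partial_s+\cA)\tilde U=\Phi$ on $[s_0,s_1]\times\cB$, and put $\hat U=e^{\theta s/r}\tilde U$ and $\hat\Phi=e^{\theta s/r}\Phi$. Then, with all norms in $X$ taken in $H^{m-1}(\cB)$,
\begin{align*}
\|P\hat U(s_0)\|&\lesssim\|P\hat U(s_1)\|+\|\hat\Phi\|_{L^2(s_0,s_1)},\\
\|\hat U\|_{L^2(s_0,s_1)}&\lesssim\|\hat U(s_0)\|+\|P\hat U(s_1)\|+\|\hat\Phi\|_{L^2(s_0,s_1)},
\end{align*}
uniformly in $s_0<s_1$.
\end{lemma}
\begin{proof}
The system is symmetric hyperbolic, and by \eqref{eq:outgoing} its boundary matrix on $\partial\cB$ is positive definite. All boundary terms in the energy estimates therefore have the good sign, and no boundary condition is needed. Extending the coefficients and the data to $\R^3$, solving, and restricting to $\cB$, we obtain a strongly continuous semigroup $e^{-s\cA}$ on each $H^n(\cB)$.

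Let $n=m-1$ be large. For $\Phi=0$, Lemma \ref{lem:top} and interpolation give
\[
\frac d{ds}\|\nabla^n\tilde U\|_{L^2}^2\le-(2\eta_*n-C)\|\nabla^n\tilde U\|_{L^2}^2+C_n\|\tilde U\|_{L^2}^2,\qquad \frac d{ds}\|\tilde U\|_{L^2}^2\le C\|\tilde U\|^2_{L^2},
\]
with $C$ independent of $n$. Hence
\[
\|e^{-s\cA}\tilde U\|_{H^n}\le C_ne^{-\eta_*ns/2}\|\tilde U\|_{H^n}+C_{n,s}\|\tilde U\|_{L^2}.
\]
The embedding $H^n(\cB)\subset L^2(\cB)$ is compact. By Hennion's theorem \cite{He}, this inequality implies that the essential spectral radius of $e^{-\cA}$ on $H^n(\cB)$ is at most $e^{-\eta_*n/2}$, which is less than $e^{-\delta/r}$ for large $n$. So the spectrum in $\{|z|\ge e^{-\delta/r}\}$ consists of finitely many eigenvalues of finite multiplicity.

Choose $\theta\in(\delta/2,\delta)$ so that none of them has modulus $e^{-\theta/r}$, and let $P$ be the spectral projection for $\{|z|>e^{-\theta/r}\}$. The semigroup is invertible on the range of $P$, and for some $c_2>0$,
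\[
e^{\theta s/r}\|e^{-s\cA}(1-P)\|+e^{-\theta s/r}\|e^{s\cA}P\|\lesssim e^{-c_2s},\qquad s\ge0 .
\]
We apply Duhamel's formula to $(1-P)\tilde U$ forward from $s_0$, and to $P\tilde U$ backward from $s_1$. Young's inequality gives both estimates.
\end{proof}

Outside the ball $\cB$ we use a ghost weight in the sense of Alinhac \cite{Al}. Let $\zeta(y)$ be smooth and nonincreasing, constant for $y\le X_1/2$, and equal to $y^{-r}$ for $y\ge X_1$. For constants $\Lambda,M\ge1$, put
\[
W_j=\Lambda^{m-j}\ell^{2j-3-2\theta}e^{M\zeta(y)},\qquad d\mathfrak m=\ell^{-3-2\theta}dx,\qquad [U]_j^2=\sum_{|\alpha|\le j}\ell^{2|\alpha|}|\partial^\alpha U|^2 .
\]
With $U_\alpha=\partial^\alpha U$ and $W=W_{|\alpha|}$, we define
\begin{multline*}
\cP(U)=\sum_{|\alpha|\le m}c_\alpha\int\Big\{\big(\partial_tW+\dv(W\bar u)\big)|U_\alpha|^2+\partial_j(Ww)A^jU_\alpha\cdot U_\alpha\\
-2W\Gamma U_\alpha\cdot U_\alpha-2W[\partial^\alpha,\cE]U\cdot U_\alpha\Big\}dx .
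\end{multline*}
This is the time derivative of $\sum c_\alpha\int W|U_\alpha|^2dx$ when $\cE U=0$.

\begin{lemma}\label{lem:P}
If $m$ is large enough, then for every $\Lambda\ge1$ there are $M$ and $c_3>0$ such that
\[
\cP(U)\le-c_3\int\ell^{-r}[U]_m^2\dm+C\int[U]_m^2\dm+C\tau^{-1-2\theta/r}\|\tilde U\|_{H^{m-1}(\cB)}^2 .
\]
\end{lemma}
\begin{proof}
The terms of the integrand in which $e^{M\zeta}$ is differentiated are at most
\[
MW\big(\partial_t\zeta+\bar u\cdot\nabla\zeta+\kappa w|\nabla\zeta|\big)|U_\alpha|^2 .
\]
For $|x|\le R$, \eqref{eq:outgoing} bounds the bracket by $y\zeta'(y)/(2r\tau)$. This quantity is nonpositive, and it equals $-\frac12|x|^{-r}$ for $y\ge X_1$. We distinguish three regions.

(i) $y\le X_1$. Here $\ell=\tau^{1/r}$, so $\partial_t\ell^{2m}=-\frac{2m}{r\tau}\ell^{2m}$. In the terms with $|\alpha|=m$, this derivative and the principal part of $[\partial^\alpha,\cE]$ combine into the expression of Lemma \ref{lem:top}. The sum of those terms is therefore at most
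\[
\tau^{-1}W_m\Big(-(2\eta_*m-C)|\nabla^mU|^2+C_m\ell^{-m}[U]_{m-1}|\nabla^mU|\Big),
\]
where $C$ does not depend on $m$, $M$, or $\theta\in(0,\delta)$. For large $m$, what remains after Young's inequality is of lower order. Together with the terms $|\alpha|<m$, it is bounded by the last term in the lemma.

(ii) $y\ge X_1$ and $|x|\le R$. By \eqref{eq:scales}, the terms in which $e^{M\zeta}$ is not differentiated are at most $C\ell^{-r}\sum_jW_j|\nabla^jU|^2$, with $C$ independent of $M$. Since $|x|\approx\ell$, the ghost weight absorbs them for large $M$.

(iii) $|x|\ge R$. Here $\ell\approx1$ and $\zeta=\tau d^{-r}$, so the integrand is at most $C[U]_m^2$.
\end{proof}

We now fix $m\ge6$ and $\theta$ so that Lemmas \ref{lem:dichotomy} and \ref{lem:P} hold.

\section{The linearized Boltzmann-Fermi-Dirac equation}\label{sec:linear}
In this section, we solve the linearized equation up to time $T$. We tie the height of the tail to the Knudsen number by setting
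\[
\eta=\eta(t,x)=c_4\eps^2,
\]
with $c_4>0$ so small that $\eta\le\eta_0$. For a function $h(t,x,v)$, the quantities $\|h\|$, $\|h\|_\pm$ and $(\cdot,\cdot)$ are computed at each $(t,x)$ in the variable $V$, with this $\eta$. Thus $\|h\|^2=w^{-3}\int h^2\omega^{-1}dv$. In the variable $V$, the collision operator acquires the factor $\beta$. In particular,
\[
\cL\coloneqq-DQ(\bar f)=\beta L .
\]
We put $[h]_j^2=\sum_{|\alpha|\le j}\ell^{2|\alpha|}\|\partial^\alpha h\|^2$ and define $[h]_{j,\pm}$ likewise. The decomposition \eqref{eq:macromicro} satisfies $[h]_j\approx[U]_j+[g]_j$, and the same holds with the index $+$. The norms for data, solutions, and sources are
\begin{gather*}
\|h_0\|_{\mathrm{in}}^2=\int[h_0]_m^2\dm\Big|_{t=0},\qquad \|h\|_\cX^2=\sup_{t<T}\int[h]_m^2\dm+\int_0^T\!\!\int\ell^{-r}[h]_{m,+}^2\dm\,dt,\\
\|S\|_\cY^2=\inf\int_0^T\!\!\int\big(\ell^r[S_1]_{m,-}^2+\beta^{-1}[S_2]_{m,-}^2\big)\dm\,dt .
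\end{gather*}
The infimum is over all decompositions $S=S_1+S_2$ with $S_2$ microscopic.

We record how the weight varies. For $0<\vartheta\le1$, we have $\mu/\omega\le(\mu\jb V^{2k}/\eta)^{\vartheta/2}$, and so $\jb V^3\mu/\omega\le C_\vartheta\eps^{-\vartheta}$. By \eqref{eq:scales},
\begin{equation}\label{eq:weight}
\ell|\nabla_x\log\omega|\lesssim1+\jb V^2\frac\mu\omega\le C_\vartheta\eps^{-\vartheta},\qquad \ell^r|\cT\log\omega|\lesssim\jb V+\jb V^3\frac\mu\omega\lesssim\jb V+\eps^{-1/2}.
\end{equation}

\subsection{Solvability before time $T$}
By Lemma \ref{lem:multi} and Proposition \ref{prop:coercive}, there are $c_*,c_5>0$ such that, at every $(t,x)$ where $\|f-\bar f\|\le c_*$,
\begin{equation}\label{eq:onesided}
(DQ(f)h,h)\le-c_5\beta\|h\|_+^2+C\beta\big(1+\|f-\bar f\|_+^2\big)\|h\|^2 .
\end{equation}

\begin{lemma}\label{lem:local}
Let $t_1<T$, and let $f\in\cS(t_1)$ satisfy $\|f-\bar f\|\le c_*$ everywhere. Then $h\mapsto(h(0),\cT h-DQ(f)h)$ is an isomorphism from $\cS(t_1)$ onto $H\times L^2(0,t_1;H_-)$.
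\end{lemma}
\begin{proof}
In this proof, constants may depend on $T$, $t_1$, and $f$. On $[0,t_1]$, the weight $w^{-3}\omega^{-1}$ is comparable to $\jb v^{2k}$, and its logarithmic derivative along $\cT$ is $O(\jb v)$. Cutoffs in $v$ and mollifiers in $x$ commute with $\cT$, so energy identities hold in $\cS(t_1)$.

Since $\gamma>1$, the first term in \eqref{eq:onesided} absorbs the derivative of the weight. Also, $\sup_x\|f-\bar f\|_+^2$ is integrable in time. Gr\"onwall's inequality thus gives the a priori estimate without $x$-derivatives. For $|\alpha|\le m$, Lemma \ref{lem:multi} and the Sobolev inequality give
\[
\int\|[\partial^\alpha,DQ(f)]h\|_-^2\,dx\lesssim\int[h]_{m-1,+}^2\,dx+\|f\|_{H_+}^2\|h\|_H^2 .
\]
We interpolate the first term between the orders $0$ and $m$, and obtain
\[
\|h\|_{\cS(t_1)}\lesssim\|h(0)\|_H+\|\cT h-DQ(f)h\|_{L^2(0,t_1;H_-)} .
\]
The same estimate holds uniformly when $-DQ(f)$ is replaced by a convex combination of itself and $\jb v^\gamma$. The operator $\cT+\jb v^\gamma$ is inverted along characteristics, and the method of continuity concludes the proof.
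\end{proof}

\subsection{The energy estimate}
The next estimate is the core of the proof. Its constants depend on neither $t_1$ nor $T$.

\begin{proposition}\label{prop:energy}
Let $h=U\cdot\varphi+g\in\cS(t_1)$ solve $\cT h+\cL h=S$, and set
\[
D(t)=\int\big(\ell^{-r}[U]_m^2+\beta[g]_{m,+}^2\big)\dm .
\]
Let $s_0=-\log T$, $s_1=-\log(T-t_1)$, and $\hat U=e^{\theta s/r}\tilde U$. Then
\[
\sup_{t\le t_1}\int[h]_m^2\dm+\int_0^{t_1}D\,dt\lesssim\|h(0)\|_{\mathrm{in}}^2+\|S\|_\cY^2+\int_{s_0}^{s_1}\|\hat U\|_{H^{m-1}(\cB)}^2\,ds .
\]
\end{proposition}
\begin{proof}
Write $S=S_1+S_2$ with $S_2$ microscopic.

\emph{Step 1: the differentiated equation.} Put $Y=\cE U$. By \eqref{eq:EM}, the equation reads
\[
\cT g+\cL g+\cM U+Y\cdot\varphi=S .
\]
We apply $\Pi$ and use that $\partial_tg$ is microscopic. This gives
\begin{equation}\label{eq:Y}
Y=\Pi S_1-\Pi(v\cdot\nabla_xg),\qquad [Y]_{m-1}\lesssim[S_1]_{m,-}+\ell^{-r}[g]_m .
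\end{equation}
For $|\alpha|\le m$, let $g_\alpha=\partial^\alpha g$ and $h_\alpha=U_\alpha\cdot\varphi+g_\alpha$. Note that $\|h_\alpha\|\approx|U_\alpha|+\|g_\alpha\|$. We differentiate the equation and use \eqref{eq:EM} for $U_\alpha$:
\begin{equation}\label{eq:halpha}
\cT h_\alpha=-\cL g_\alpha-[\partial^\alpha,\cL]g-[\partial^\alpha,\cM]U-([\partial^\alpha,\cE]U)\cdot\varphi-Y^{(\alpha)}+\partial^\alpha S,
\end{equation}
where $Y^{(\alpha)}=\partial^\alpha(Y\cdot\varphi)-(\partial^\alpha Y)\cdot\varphi$. The first three terms on the right are microscopic. By \eqref{eq:scales} and Lemma \ref{lem:multi},
\begin{equation}\label{eq:commutators}
\begin{gathered}
\ell^{|\alpha|}\|[\partial^\alpha,\cL]g\|_-\lesssim\beta[g]_{|\alpha|-1,+},\qquad \ell^{|\alpha|}\|Y^{(\alpha)}\|\lesssim[Y]_{m-1},\\
\ell^{|\alpha|}\big(\|[\partial^\alpha,\cM]U\|+|[\partial^\alpha,\cE]U|\big)\lesssim\ell^{-r}[U]_m .
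\end{gathered}
\end{equation}
No term on the right of \eqref{eq:halpha} has more than $m$ derivatives. We may therefore differentiate
\[
E(t)=\sum_{|\alpha|\le m}c_\alpha\int W\|h_\alpha\|^2\,dx\approx\int[h]_m^2\dm,\qquad W=W_{|\alpha|},
\]
and we find
\begin{equation}\label{eq:dE}
E'=\sum_{|\alpha|\le m}c_\alpha\int W\big((\Theta h_\alpha,h_\alpha)+2(\cT h_\alpha,h_\alpha)\big)dx,\qquad \Theta=\cT\log\frac W{w^3\omega}.
\end{equation}

\emph{Step 2: the dissipation.} By \eqref{eq:coercive} and the first bound in \eqref{eq:commutators}, we can fix $\Lambda$ so large that, pointwise in $(t,x)$,
\[
\sum_\alpha c_\alpha W\big(\cL g_\alpha+[\partial^\alpha,\cL]g,\,g_\alpha\big)\ge\frac{c_1}2\beta\sum_\alpha c_\alpha W\|g_\alpha\|_+^2 .
\]
The factor $e^{M\zeta}$ is common to all terms, so $\Lambda$ does not depend on $M$. We then fix $M$ by Lemma \ref{lem:P}.

\emph{Step 3: the macroscopic terms.} Let $q=\eta\jb V^{-2k}$, so that $1-\mu/\omega=q/\omega$. For any function $n$,
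\begin{equation}\label{eq:defect}
|(n,\varphi_i)-(\Pi n)_i|=\Big|\int ne_i\frac q\omega\,dV\Big|\le\|n\|_-\Big(\int\jb V^\gamma e_i^2q\,dV\Big)^{1/2}\lesssim\eps\|n\|_- .
\end{equation}
Next let $\Theta_0=\cT\log(W/w^3\mu)$. Then $|\Theta|+|\Theta_0|\lesssim\ell^{-r}\jb V^3$ and $|\Theta-\Theta_0|\lesssim\ell^{-r}\jb V^3q/\omega$. Hence, for a constant vector $\xi\in\R^5$,
\[
(\Theta\,\xi\cdot\varphi,\xi\cdot\varphi)=\int\Theta_0\frac{(\xi\cdot\varphi)^2}\mu\,dV+O(\eps^2\ell^{-r}|\xi|^2).
\]
Expanding $\int\cT\big(Ww^{-3}(\xi\cdot\varphi)^2/\mu\big)dv$ by the product rule, we obtain
\[
W\int\Theta_0\frac{(\xi\cdot\varphi)^2}\mu\,dV=\big(\partial_tW+\dv(W\bar u)\big)|\xi|^2+\partial_j(Ww)A^j\xi\cdot\xi-2W\Gamma\xi\cdot\xi .
\]
We use this at each point with $\xi=U_\alpha$, and we use \eqref{eq:defect} with $n=([\partial^\alpha,\cE]U)\cdot\varphi$. It follows that the terms
\[
(\Theta\,U_\alpha\cdot\varphi,U_\alpha\cdot\varphi)-2\big(([\partial^\alpha,\cE]U)\cdot\varphi,U_\alpha\cdot\varphi\big)
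\]
contribute at most $\cP(U)+C\int\eps\ell^{-r}[U]_m^2\dm$ to \eqref{eq:dE}.

\emph{Step 4: the remaining terms.} By \eqref{eq:defect}, a microscopic term paired with $U_\alpha\cdot\varphi$ gains a factor $\eps$. This cancels the size of the collision rate, since $\eps\beta\approx\ell^{-r}$. For $(\Theta g_\alpha,g_\alpha)$ we use $|\Theta|\lesssim\ell^{-r}(\jb V+\eps^{-1/2})$, which follows from \eqref{eq:weight}. With \eqref{eq:Y} and \eqref{eq:commutators}, all remaining terms are bounded by a constant times the $d\mathfrak m$-integral of
\begin{multline*}
\eps\ell^{-r}[U]_m^2+\ell^{-r}[U]_m[g]_{m,+}+\ell^{-r}\sum_{|\alpha|\le m}\ell^{2|\alpha|}\big((\jb V+\eps^{-1/2})g_\alpha,g_\alpha\big)\\
+[S_1]_{m,-}\big([U]_m+[g]_{m,+}\big)+[S_2]_{m,-}\big(\eps[U]_m+[g]_{m,+}\big).
\end{multline*}
For every $\vartheta>0$, we have
\begin{gather*}
\ell^{-r}[U]_m[g]_{m,+}\le\vartheta\beta[g]_{m,+}^2+C_\vartheta\eps\ell^{-r}[U]_m^2,\\
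\eps\ell^{-r}\le\vartheta\ell^{-r}+C_\vartheta,\qquad \ell^{-r}(\jb V+\eps^{-1/2})\le\vartheta\beta\jb V^\gamma+C_\vartheta .
\end{gather*}
The last two inequalities hold for small $\ell$ because $\eps$ is small. For $\ell$ bounded below, they hold because $\gamma>1$. We apply Young's inequality to the source terms and use Lemma \ref{lem:P}. For some $c_6>0$, this gives
\[
E'+c_6D\le CE+C\int\big(\ell^r[S_1]_{m,-}^2+\beta^{-1}[S_2]_{m,-}^2\big)\dm+C\tau^{-1}\|\hat U\|_{H^{m-1}(\cB)}^2 .
\]
Since $T\le1$ and $ds=dt/\tau$, Gr\"onwall's inequality proves the proposition.
\end{proof}

\subsection{Removal of the unstable modes}
By density, there is a finite-dimensional space $\cZ\subset C_c^\infty(\R^3;\R^5)$ such that $z\mapsto P(z|_\cB)$ is an isomorphism from $\cZ$ onto the range of $P$. For $z\in\cZ$, we put
\[
z_T(x)=T^{\theta/r}z(x/T^{1/r}).
\]
For small $T$, this function is supported in $\{|x|\le R\}$, and $\|z_T\cdot\varphi\|_{\mathrm{in}}\lesssim|z|$.

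\begin{proposition}\label{prop:linear}
Let $T$ be small enough, $\|h_0\|_{\mathrm{in}}<\infty$, and $S\in\cY$. There is a unique $z\in\cZ$ such that the solution of
\[
\cT h+\cL h=S,\qquad h(0)=h_0+z_T\cdot\varphi
\]
belongs to $\cX$. The map $\mathcal G:(h_0,S)\mapsto(h,z)$ is linear, and $\|h\|_\cX+|z|\lesssim\|h_0\|_{\mathrm{in}}+\|S\|_\cY$.
\end{proposition}
\begin{proof}
For every $z$, Lemma \ref{lem:local} gives a solution on $[0,T)$. Its macroscopic part satisfies $(\partial_s+\cA)\tilde U=\Phi$ in $\cB$, where $\Phi=\tau\tilde Y$. On this ball $\ell^r=\tau$ and $\eps\le T^{\delta/r}$. So \eqref{eq:Y} gives
\[
\int_{s_0}^{s_1}\|\hat\Phi\|_{H^{m-1}(\cB)}^2\,ds\lesssim\|S\|_\cY^2+T^{\delta/r}\int_0^{t_1}D\,dt .
\]
Also, $\|\hat U(s_0)-z\|_{H^{m-1}(\cB)}\lesssim\|h_0\|_{\mathrm{in}}$. The first estimate in Lemma \ref{lem:dichotomy} now bounds $|z|$, and the second bounds $\hat U$ in $L^2(s_0,s_1)$. We insert both bounds in Proposition \ref{prop:energy}. For small $T$, the term $T^{\delta/r}\int D\,dt$ is absorbed, and
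\begin{equation}\label{eq:shoot}
|z|^2+\sup_{t\le t_1}\int[h]_m^2\dm+\int_0^{t_1}D\,dt\lesssim\|h_0\|_{\mathrm{in}}^2+\|S\|_\cY^2+\|P\hat U(s_1)\|^2 .
\end{equation}

The map $z\mapsto P\hat U(s_1)$ is affine between spaces of equal finite dimension. Its linear part is injective, by \eqref{eq:shoot} with $h_0=0$ and $S=0$. So it has a zero $z(t_1)$. By \eqref{eq:shoot}, these zeros are bounded, and they converge to some $z$ along a sequence $t_1\to T$. The corresponding solutions converge on compact subintervals of $[0,T)$. Since $D\gtrsim\int\ell^{-r}[h]_{m,+}^2\dm$, the limit satisfies the stated bound.

For uniqueness, let $h\in\cX$ be a solution with $h_0=0$ and $S=0$. Then $\hat U\in L^2(s_0,\infty;H^{m-1}(\cB))$, so $\hat U(s_1)\to0$ along a sequence $s_1\to\infty$. By \eqref{eq:shoot}, $z=0$. Linearity follows from uniqueness.
\end{proof}

\section{Construction of the imploding solution}\label{sec:construction}
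In this section, we prove Theorems \ref{thm:main} and \ref{thm:moments}. We first estimate the nonlinear term
\[
\cN(h)=Q(\bar f+h)+\cL h .
\]

\begin{lemma}\label{lem:nonlinear}
We have $[h]_{m-2}\lesssim\eps^{1/2}\|h\|_\cX$ pointwise. For $h_1,h_2$ in the unit ball of $\cX$,
\[
\|\cN(h_1)-\cN(h_2)\|_\cY\lesssim\big(\|h_1\|_\cX+\|h_2\|_\cX\big)\|h_1-h_2\|_\cX .
\]
\end{lemma}
\begin{proof}
Let $3\vartheta=2\theta-\delta$, which is positive. By \eqref{eq:weight}, the velocity norms at the points of a ball whose radius is a small multiple of $\ell^{1+\vartheta}$ are uniformly equivalent. The Sobolev inequality on such a ball gives, at each time,
\begin{equation}\label{eq:sobolev}
[h]_{m-2}^2\lesssim\eps\int[h]_m^2\dm,\qquad \ell^{-r}[h]_{m-2,+}^2\lesssim\eps\int\ell^{-r}[h]_{m,+}^2\dm .
\end{equation}
This proves the first claim.

The function $\cN(h_1)-\cN(h_2)$ is microscopic. It is a sum of terms $Q_2$ and $Q_3$ in which one argument is $h=h_1-h_2$, another is $h_1$ or $h_2$, and the third, if any, is $\bar f$, $h_1$, or $h_2$. We have $[\bar f]_{m,+}\lesssim1$. In the Leibniz rule, at most one argument receives more than $m-2$ derivatives. By Lemma \ref{lem:multi}, a term $n$ with arguments $h,h_i$ or $h,h_i,\bar f$ satisfies
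\[
\beta^{-1}[n]_{m,-}^2\lesssim\eps^{-1}\ell^{-r}\big([h]_m^2[h_i]_{m-2,+}^2+[h]_{m,+}^2[h_i]_{m-2}^2+[h]_{m-2}^2[h_i]_{m,+}^2+[h]_{m-2,+}^2[h_i]_m^2\big).
\]
We apply \eqref{eq:sobolev} to the factor of order $m-2$, which cancels $\eps^{-1}$, and integrate. If the third argument is $h_1$ or $h_2$, there is one more factor of order $m-2$ without the index $+$, and it is bounded by the first claim.
\end{proof}

The error $\cT\bar f$ is too large near the singularity to be treated as a source in $\cY$. We remove it with the first Chapman-Enskog correction.

\begin{lemma}\label{lem:corrector}
Let $T^{1/r}\le R_1\le R/2$. There is a function $f_c$, belonging to $\cS(t_1)$ for all $t_1<T$, such that $S_0=-\cT\bar f-\cT f_c-\cL f_c$ satisfies
\[
\|f_c(0)\|_{\mathrm{in}}+\|f_c\|_\cX+\|S_0\|_\cY\le CR_1^{\delta-\theta}+C(R_1)T^{1/2},
\]
with $C$ independent of $R_1$.
\end{lemma}
\begin{proof}
For $|x|\le R$, Lemma \ref{lem:euler} and Proposition \ref{prop:coercive} give a unique microscopic $f_1$ with $\cL f_1=-\cT\bar f$. The operator $\cL$ is an isomorphism between the microscopic subspaces of $L^2(\jb v^{2k\pm\gamma}dv)$, and it depends smoothly on $(t,x)$. So $f_1$ is smooth in $(t,x)$. We differentiate its equation and use Lemma \ref{lem:multi} and \eqref{eq:scales}. By induction on the order,
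\[
\ell^{rj+|\alpha|}\|\partial_t^j\partial^\alpha f_1\|_+\lesssim\beta^{-1}\ell^{-r}\approx\eps,\qquad j\le1,\quad|\alpha|\le m+1 .
\]

Let $f_c=\chi_{R_1}f_1$, so that $S_0=-(1-\chi_{R_1})\cT\bar f-\cT f_c$. Since $|v|\lesssim w\jb V$ and $\gamma\ge1$, we have $[f_c]_{m,+}+\ell^r[\cT f_c]_{m,-}\lesssim\eps$. The squared norms of $f_c(0)$, $f_c$, and $\cT f_c$ are therefore bounded by a constant times
\[
\sup_t\int_{|x|\le2R_1}\ell^{2\delta-2\theta-3}\,dx+\int_0^T\!\!\int_{|x|\le2R_1}\ell^{2\delta-2\theta-3-r}\,dx\,dt\lesssim R_1^{2\delta-2\theta}.
\]
The remaining term of $S_0$ is supported where $\ell\gtrsim R_1$, so its squared norm in $\cY$ is at most $C(R_1)T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: the initial data.} For $z\in\cZ$ with $|z|\le1$, and with $V$ evaluated at $t=0$, let
\[
f_0^z=\frac1{1+\exp\big(|V|^2+a-z_T\cdot e(V)\big)},\qquad \mathcal R(z)=f_0^z-\bar f(0)-z_T\cdot\varphi,
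\]
where $e=(e_0,\dots,e_4)$. For small $T$, the function $f_0^z$ is a smooth local equilibrium. As a function of $(z_T,V)$, it is bounded by $Ce^{-3|V|^2/4}$ together with each of its derivatives, and its linear part in $z_T$ is $z_T\cdot\varphi$. Taylor's formula gives $\mathcal R(0)=0$ and
\[
\|\mathcal R(z_1)-\mathcal R(z_2)\|_{\mathrm{in}}\lesssim T^{\theta/r}|z_1-z_2| .
\]

We have $f_0^z=f_\infty$ for $|x|\ge2R$. For $|x|\le2R$, we have $w+|\bar u|\le C|x|^{1-r}$ with $C$ independent of $R$ and $T$. Hence
\[
\|f_0^z-f_\infty\|_{L^1_8}\le C\int_{|x|\le2R}|x|^{-11(r-1)}\,dx .
\]
Since $11(r-1)<11(2-\sqrt3)<3$, the right side tends to zero with $R$. We fix $R\le\vartheta_0/2$ so that it is at most $\vartheta_0$.

\emph{Step 2: the fixed point.} The function $f=\bar f+f_c+h$ solves \eqref{eq:BFD} with datum $f_0^z$ if
\[
(h,z)=\mathcal G\big(\mathcal R(z)-f_c(0),\ S_0+\cN(f_c+h)\big).
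\]
We choose a small radius $\vartheta_1$, then $R_1$, and then $T$. By Proposition \ref{prop:linear} and Lemmas \ref{lem:nonlinear} and \ref{lem:corrector}, the right side is a contraction on the ball of radius $\vartheta_1$ in $\cX\times\cZ$, and $\|f_c\|_\cX\le\vartheta_1$. The fixed point gives a strong solution $f$ on $[0,T)$ with $f_0=f_0^z$. By Lemma \ref{lem:nonlinear},
\begin{equation}\label{eq:close}
\|f-\bar f\|\le C\vartheta_1\ell^{\delta/2}\le c_*/2\qquad\text{on }[0,T)\times\T^3 .
\end{equation}

\emph{Step 3: smoothness.} Fix $t_1<T$. By Lemma \ref{lem:multi}, the map $\tilde f\mapsto(\tilde f(0),\cT\tilde f-Q(\tilde f))$ is a continuous polynomial from $\cS(t_1)$ to $H\times L^2(0,t_1;H_-)$. By Lemma \ref{lem:local}, it is a diffeomorphism near $f$. For $\xi=(\xi_1,\xi_2)\in\R^6$, the Galilean transform
\[
f^\xi(t,x,v)=f(t,x+\xi_1+t\xi_2,v+\xi_2)
\]
solves the same equation, and it tends to $f$ in $\cS(t_1)$ as $\xi\to0$. Its initial datum depends smoothly on $\xi$ in $H$. Hence $\xi\mapsto f^\xi\in\cS(t_1)$ is smooth near $0$.

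It follows that all derivatives of $f$ in $(x,v)$ belong to $C([0,t_1];H)$. The Sobolev inequality gives the pointwise bounds in (1), and the equation shows that $f$ is $C^1$ in $t$. The conservation laws hold because $Q(f)$ is microscopic.

\emph{Step 4: the Pauli bound and uniqueness.} Let $f^\flat=\min\{\max\{f,0\},1\}$ and $n=f-f^\flat$. Where $n>0$, we have $f^\flat=1$ and $Q(f^\flat)\le0$. Where $n<0$, we have $f^\flat=0$ and $Q(f^\flat)\ge0$. Thus
\[
\cT(n^2)=2nQ(f)\le2n\big(Q(f)-Q(f^\flat)\big).
\]
Since $|f^\flat-\bar f|\le|f-\bar f|$, inequality \eqref{eq:onesided} applies on the segment from $f^\flat$ to $f$. As in Lemma \ref{lem:local}, we get on $[0,t_1]$
\[
\frac d{dt}\int\|n\|^2dx\le C(t_1,T)\big(1+\|f-\bar f\|_{H_+}^2\big)\int\|n\|^2dx .
\]
As $n(0)=0$, we conclude that $0\le f\le1$.

If $\tilde f$ is another strong solution with the same datum, the same inequality, with $\|\tilde f-\bar f\|_{H_+}^2$ added to the coefficient, holds for $n=f-\tilde f$ as long as $\sup_x\|\tilde f-\bar f\|\le c_*$. By \eqref{eq:close} and continuity in time, $\tilde f=f$ on $[0,T)$.

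\emph{Step 5: the implosion.} By the Cauchy-Schwarz inequality and \eqref{eq:close},
\begin{equation}\label{eq:L1close}
\int\jb V^{k-2}|f-F(V)|\,dV\lesssim\vartheta_1\ell^{\delta/2}.
\end{equation}
For $x=\tau^{1/r}X$ with $|x|\le R$ and $v=\tau^{1/r-1}\xi$, we have $V=\kappa(\xi-\bU(X))/\bC(X)$. So \eqref{eq:L1close} proves (3).

Since $w\gtrsim1$ and $|\bar u|\lesssim w$, we have $\int\bar f\jb v^sdv\approx w^{3+s}$. By \eqref{eq:L1close}, replacing $\bar f$ by $f$ changes this integral by $O(\vartheta_1w^{3+s})$ when $s\le k-2$. For small $\vartheta_1$, this and \eqref{eq:scales} prove (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
By Theorem \ref{thm:main}-(2), $\|f(t)\|_{L^1_9}\approx\int(\tau^{1/r}+|x|)^{-12(r-1)}dx$. This tends to infinity, because $12(r-1)\ge3$ by \eqref{eq:r}. By Theorem \ref{thm:main}-(3) at $X=0$, for $t$ close to $T$ the function $f(t,0,\cdot)$ exceeds a fixed positive constant at some $v$ with $|v|\ge\tau^{1/r-1}$. Hence $\|f(t)\|_{L^\infty_s}\gtrsim\tau^{-s(r-1)/r}$.
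\end{proof}

\section{Uniqueness among finite-energy solutions}\label{sec:weak}
In this section, we prove Theorem \ref{thm:weak}. We use the one-sided $L^1_2$ estimate of Lu and Wennberg \cite{LW}, which also underlies the stability theorem of \cite{AP}. Its constant depends on only one of the two functions, so it can be applied at each $x$ with no control on the local moments of the other.

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Let $g$ be a finite-energy solution, and fix $t_1<T$. On $[0,t_1]$ we have $f\le C\jb v^{-k}$. Here and below, constants may depend on $t_1$ and $T$. Put $\psi=\jb v^2$, $\Psi=\psi\one_{f>g}$, and $\Delta=\Psi'+\Psi'_*-\Psi-\Psi_*$.

On $\{f>g\}$, the loss term of $Q(g)$ is at most $Cf\jb v^\gamma\int g_*\jb{v_*}^2dv_*$. So the positive part of $\Psi(Q(f)-Q(g))$ is integrable in $(t,x,v)$, and the following manipulations are valid in $[-\infty,\infty)$. Symmetrization gives
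\[
\int\Psi\big(Q(f)-Q(g)\big)dv=\frac12\int B\,(\Sigma_1+\Sigma_2)\,\Delta\,d\sigma dv_*dv,
\]
where
\[
\Sigma_1=(ff_*-gg_*)(1-g')(1-g'_*),\qquad \Sigma_2=ff_*\big((1-f')(1-f'_*)-(1-g')(1-g'_*)\big).
\]

We claim that
\[
(ff_*-gg_*)\Delta\le f\psi\,|f_*-g_*|+f_*\psi_*\,|f-g| .
\]
If $f>g$ and $f_*>g_*$, then $\Delta\le0$ by conservation of energy. If $f\le g$ and $f_*\le g_*$, then $\Delta\ge0$. In both cases the left side is nonpositive. If $f>g$ and $f_*\le g_*$, then
\[
-\psi\le\Delta\le\psi_*,\qquad -f(g_*-f_*)\le ff_*-gg_*\le(f-g)f_*,
\]
and the claim follows. The last case is symmetric. Since $\gamma\le2$, the contribution of $\Sigma_1$ is at most $C\int|f-g|\psi\,dv$.

Next, $|\Sigma_2\Delta|\le ff_*(\psi+\psi_*)\big(|f'-g'|+|f'_*-g'_*|\big)$. We exchange the pre- and post-collision velocities. The contribution of $\Sigma_2$ is then at most $C\int|f-g|\,Q^+(f\psi,f\psi)\,dv$, and $Q^+(f\psi,f\psi)$ is bounded by Lemma \ref{lem:gain}.

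We integrate $\psi(f-g)^+$ along characteristics and obtain
\[
\|(f-g)^+(t)\|_{L^1_2}\le C\int_0^t\|(f-g)(t')\|_{L^1_2}\,dt' .
\]
Finally, $\|g(t)\|_{L^1_2}\le\|f_0\|_{L^1_2}=\|f(t)\|_{L^1_2}$ implies $\|f-g\|_{L^1_2}\le2\|(f-g)^+\|_{L^1_2}$. Gr\"onwall's inequality gives $g=f$ on $[0,t_1]$.
\end{proof}

\end{document}
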